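# Sharp stability of the rotation relation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hua and Lin proved that the relation $uv=e^{2\pi i\theta}vu$ is stable in simple C\*-algebras of tracial rank zero, subject to a trace condition. We determine the modulus of stability, up to an absolute constant, for every real $\theta$ and in a larger class of algebras. For irrational $\theta$ the critical Hölder exponent is the reciprocal of the irrationality exponent of $\theta$. We also prove the optimal square-root bound for almost commuting unitaries with zero Bott element, in every unital C\*-algebra of stable rank one. For matrices this improves the exponent $2/15$ to $1/2$.

## 1. Introduction

Write $e(t)=e^{2\pi it}$ and $\|t\|_{\mathbb Z}=\operatorname{dist}(t,\mathbb Z)$. A *pair* in a unital C\*-algebra $A$ is a pair of unitaries $\sigma=(u,v)$. Its *$\theta$-defect* is $\|uv-e(\theta)vu\|$, and it is *exact* if this is zero. Expressions such as $\|X\sigma-\sigma'X\|$ denote the maximum over the two coordinates.

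If the defect is less than $2$, then $uvu^*v^*=e(h)$ for a unique self-adjoint $h$ with spectrum in $(\theta-\frac12,\theta+\frac12)$. The *trace condition* is
$$\tau(h)=\theta\quad\text{for every tracial state }\tau\text{ of }A.\tag{T}$$

### Known results

Hua and Lin [HL] proved the following. For each $\theta$ and $\varepsilon>0$ there is $\delta>0$ such that, in any unital simple C\*-algebra of tracial rank zero, a pair with defect less than $\delta$ satisfying (T) is within $\varepsilon$ of an exact pair. The matrix case was known for $\theta=0$ [GL, ELP] and for rational $\theta$ [EL]. Extensions to more unitaries and to tracial rank one are in [HW, CH]. These results give no rate. Gerhold and Shalit [GS] treat irrational $\theta$ after infinite ampliation.

The best rates I know of in the literature concern matrices with defect $\delta$.

- For almost commuting self-adjoint matrices, Kachkovskiy and Safarov [KS] proved the optimal bound $C\delta^{1/2}$. Their theorem extends to real rank zero under an index condition.
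- For unitaries and $\theta=0$, Dor-On, Hall and Kachkovskiy [DHK] proved $C\delta^{2/15}$.
- For unitaries and rational $\theta$, Herrera [He] proved $C_\theta\delta^{1/16}$, where $C_\theta$ depends on the denominator.

I know of no earlier rate in the Hua–Lin theorem for any irrational $\theta$.

### New results

Let $\mathcal C$ be the class of unital simple C\*-algebras $A$ of real rank zero and stable rank one that have tracial states and satisfy the following comparison property: if $x\in K_0(A)$ and $\tau(x)>0$ for all tracial states $\tau$, then $x\ge0$. This class contains all matrix algebras, all II$_1$ factors, and all unital simple algebras of tracial rank zero [L2, Ch. 3].

For $0<\delta\le1$, let $s_\theta(\delta)$ be the supremum of the distance from $\sigma$ to the exact pairs in $A$. The supremum is over all $A\in\mathcal C$ and all pairs $\sigma$ in $A$ that satisfy (T) and have $\theta$-defect at most $\delta$. Put
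$$\omega_\theta(\delta)=\sqrt\delta+\sup_{k\ge1,\ k\theta\notin\mathbb Z}\ \min\Big(\frac1k,\ \frac{\delta}{\|k\theta\|_{\mathbb Z}}\Big),$$
where an empty supremum is $0$.

**Theorem A.** *There is an absolute constant $C$ such that for all $\theta\in\mathbb R$ and $0<\delta\le1$,*
$$C^{-1}\omega_\theta(\delta)\le s_\theta(\delta)\le C\,\omega_\theta(\delta).$$
*The lower bound already holds among infinite-dimensional algebras of tracial rank zero.*

Since $\omega_\theta(\delta)\to0$ as $\delta\to0$, this contains the Hua–Lin theorem, which we do not use.

**Corollary.**

1. *Let $\theta$ be irrational and $0<\alpha\le\frac12$. Then $s_\theta(\delta)/\delta^\alpha$ is bounded if and only if $\inf_k k^{1/\alpha-1}\|k\theta\|_{\mathbb Z}>0$. Thus the supremum of the valid exponents is $1/\mu(\theta)$, where $\mu$ is the irrationality exponent. The exponent $\frac12$ holds exactly for badly approximable $\theta$, and no exponent holds for Liouville $\theta$.*
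2. *For $\delta\le q^{-2}$, $s_{p/q}(\delta)$ is comparable to $\sqrt\delta$, with constants independent of $p$ and $q$.*
3. *In the Hua–Lin theorem, $\delta$ cannot be chosen independently of $\theta$.*

The next theorem needs neither simplicity nor real rank zero.

**Theorem B.** *There are absolute constants $c,C>0$ with the following property. Let $u,v$ be unitaries in a unital C\*-algebra of stable rank one, with $\|[u,v]\|\le c$ and $\operatorname{bott}(u,v)=0$. Then $(u,v)$ is within $C\|[u,v]\|^{1/2}$ of a commuting pair.*

The exponent is optimal already for $2\times2$ matrices (Section 5).

The other ingredient of Theorem A is a quantitative uniqueness theorem. Let $d(\sigma,\sigma')$ be the infimum of $\|Z\sigma Z^*-\sigma'\|$ over unitaries $Z\in A$. The Bott class $b_\theta(\sigma)\in K_0(A)$ is recalled in Section 2.

**Theorem C.** *Let $A\in\mathcal C$ and let $\theta=p/q$ be in lowest terms. Let $\sigma=(u,v)$ and $\sigma'=(u',v')$ have $\theta$-defect at most $\delta\le1$. If $[u]=[u']$ and $[v]=[v']$ in $K_1(A)$, and $b_\theta(\sigma)=b_\theta(\sigma')$, then*
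$$d(\sigma,\sigma')\le C\,(q^{-1}+q\delta)$$
*with an absolute constant $C$.*

The constants in Theorems A and B are not explicit, because two local steps use compactness.

### Sources of the methods

Section 3 uses towers in the spirit of Elliott–Evans [EE], together with Berg's technique [Be]. Section 4 follows the strategy of Davidson [Da] and [KS]: dilate to an exact solution, and then modify the dilation. The way we remove part of the spectrum comes from [FR, Lo, ELP]. Tensoring with clock and shift matrices appears in [HL], and the reduction of rational angles to a symmetric commuting problem appears in [He]. The quadratic estimate for compressions is also used in [DHK].

## 2. Preliminaries

All constants in $O(\cdot)$ are absolute. The letter $\tau$ ranges over tracial states, extended to matrices without normalization.

### Standard facts

**(F1)** Stable rank one passes to matrix algebras, hereditary subalgebras, and quotients $\prod D_n/\bigoplus D_n$. If $D$ is unital of stable rank one, then it has cancellation of projections and $U(D)/U_0(D)\cong K_1(D)$ [Ri]. Moreover, $K_0(J)\to K_0(D)$ is injective for every hereditary subalgebra $J$. Indeed, $J$ is full in the ideal $I$ it generates, and the index map $K_1(D/I)\to K_0(I)$ vanishes because unitaries lift.

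**(F2)** In real rank zero, every unitary in $U_0$ is a limit of unitaries with finite spectrum [L1]. For $A\in\mathcal C$, the group $K_0(A)$ has Riesz interpolation [Zh].

**(F3)** The class $\mathcal C$ is closed under matrix algebras and nonzero corners, and these operations preserve K-theory. A nonzero projection has trace bounded below, uniformly in $\tau$. If $A\in\mathcal C$ is infinite-dimensional, every nonzero projection has nonzero subprojections of uniformly arbitrarily small trace.

**(F4)** (Friis–Rørdam [FR].) For every $\varepsilon>0$ there is $\varepsilon'>0$ such that, in any C\*-algebra of stable rank one, two self-adjoint contractions with commutator of norm at most $\varepsilon'$ are within $\varepsilon$ of commuting self-adjoint elements.

We also use three elementary estimates. We identify $\mathbb T$ with $\mathbb R/\mathbb Z$.

**(E1)** Fix $\varphi_0\in C_c^\infty(\mathbb R)$. For small $r$, regard $\varphi(t)=\varphi_0(t/r)$ as a function on $\mathbb T$. Then $\sum_n|n\hat\varphi(n)|=O(1/r)$. Hence $\|\varphi(u)-\varphi(u')\|=O(\|u-u'\|/r)$ for unitaries $u,u'$.

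**(E2)** Let $u$ have finite spectrum, with spectral projections $\chi(\cdot)$, and suppose $\|uxu^*-e(\theta)x\|\le\delta$. Take $0\le\varphi_0\le1$ supported in $(-1,1)$, with $\varphi_0(0)=1$. Then $x_0=\sum_n\hat\varphi(n)e(-n\theta)u^nxu^{-n}$ satisfies
$$\|x-x_0\|=O(\delta/r),\qquad \chi(t)x_0\chi(s)=\varphi(t-s-\theta)\,\chi(t)x\chi(s).$$

**(E3)** Suppose $\|X\|=O(1)$, $X^*X\ge\frac16$ and $\|X\sigma-\sigma'X\|\le\varepsilon$. Then $X^*X$ commutes with $\sigma$ up to $O(\varepsilon)$. So the isometry $X|X|^{-1}$ intertwines $\sigma$ and $\sigma'$ up to $O(\varepsilon)$.

### The Bott class

Let $\sigma$ have $\theta$-defect less than $2$. Let $v_t$ be the usual rotation path from $v\oplus1$ to $1\oplus v$. The path $e(th)\oplus1$, followed by $(u\oplus1)v_t(u^*\oplus1)v_t^*$, is a loop. Its class in $\pi_1(U_\infty(A))\cong K_0(A)$ is $b_\theta(\sigma)$.

This class is natural, additive, and invariant under conjugation. It is constant along paths of pairs with defect less than $2$. In particular, pairs of defect at most $1$ at distance at most $1/10$ have the same class.

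The trace of the class of a loop $\gamma$ is $\frac1{2\pi i}\int\tau(\gamma'\gamma^{-1})$ [HS]. A path of commutators contributes zero, so
$$\tau(b_\theta(\sigma))=\tau(h).\tag{1}$$
This is a form of the Exel trace formula [Ex, HL]. If the defect is at most $\delta$, then $\|h-\theta\|\le\delta/4$.

### Standard pairs

On $\ell^2(\mathbb Z/n)$, let $\Omega_n$ be multiplication by $e(t/n)$ and let $S_n$ be the forward shift. Then $\Omega_nS_n^b=e(b/n)S_n^b\Omega_n$.

A *standard pair* with data $(n_i,b_i,g_i)$ is the image of $\bigoplus_i(\Omega_{n_i},S_{n_i}^{b_i})$ under a unital embedding $\bigoplus_iM_{n_i}\to A$ whose minimal projections have classes $g_i\in K_0(A)$. For $A\in\mathcal C$, such an embedding exists whenever $g_i>0$ and $\sum n_ig_i=[1]$, and it is unique up to conjugation. If all $|b_i/n_i-\theta|<\frac12$, then (1) in $M_{n_i}$ shows that the Bott class is $\sum b_ig_i$.

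**Lemma 2.1.** *Let $A\in\mathcal C$ and $x\in K_0(A)^r$. Let $L_1,\dots,L_s$ be integer linear forms with each $L_j(x)$ positive and nonzero. Then $x=\sum_ix^{(i)}g_i$, a finite sum, where $g_i>0$, $x^{(i)}\in\mathbb Z^r$ and $L_j(x^{(i)})\ge0$ for all $i,j$.*

*Proof.* This is trivial for a matrix algebra, so let $A$ be infinite-dimensional. Then $K_0(A)$ has strict interpolation. Indeed, if $a_1,a_2<b_1,b_2$, we can interpolate between the $a_i+g$ and the $b_j-g$, for some $g>0$ of small trace.

Map a free abelian group $H$ onto $K_0(A)$. Let $H^+$ consist of $0$ and the elements whose image is positive and nonzero. Then $H$ is directed, and it is unperforated by comparison. It has interpolation: given $a_1,a_2\le b_1,b_2$ in $H$, either some $a_i$ equals some $b_j$, or all four inequalities are strict in $K_0(A)$.

By the Effros–Handelman–Shen theorem [EHS], $H$ is an inductive limit of groups $\mathbb Z^k$ with the coordinatewise order. Lift $x$ to $H^r$, and then to a stage at which all the $L_j$ are nonnegative. Take the $g_i$ to be the nonzero images in $K_0(A)$ of the basis vectors. ∎

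**Lemma 2.2.** *Let $A\in\mathcal C$.*

1. *Let $0<\varepsilon<\frac12$, and let $b\in K_0(A)$ satisfy $|\tau(b)-\theta|<\varepsilon$ for all $\tau$. Then there is a standard pair with $\sum b_ig_i=b$ and all $|b_i/n_i-\theta|<\varepsilon$. Its defect is at most $2\pi\varepsilon$.*
2. *A standard pair with all $|b_i/n_i-\theta|<\frac12$ can be modified to have any prescribed $K_1$-classes, without changing its defect or its Bott class.*

*Proof.* (1) Choose rationals with $\theta-\varepsilon<r_1<\tau(b)<r_2<\theta+\varepsilon$ for all $\tau$. Apply Lemma 2.1 to $(n,b)=([1],b)$ and the forms $n$, $b-r_1n$, $r_2n-b$, with denominators cleared. Terms with $n_i=0$ have $b_i=0$ and can be discarded.

(2) We may assume that $A$ is infinite-dimensional. After splitting $g_1$, there are at least two summands, each lying in a corner $M_n(gAg)$.

In one summand, multiply $v$ by $1+f\otimes(y-g)$, where $y\in U(gAg)$ and $f$ is a rank-one projection commuting with $\Omega_n$. In another summand, modify $u$ in the same way, with $f$ commuting with $S_n$. This leaves $uvu^*v^*$ unchanged and realizes arbitrary $K_1$-classes.

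Each modified summand is the image of a pair in $M_n(C(\mathbb T))$. There a trace detects $K_0$, so the Bott class is unchanged by (1). ∎

### A dilation

Let $\theta=p/q$, and let $M\ge2$ be a multiple of $q$. Define an exact pair $\rho_M$ on $\ell^2((\mathbb Z/M)^2)$ by
$$\xi_{j,k}\mapsto\xi_{j+1,k},\qquad \xi_{j,k}\mapsto e(-j\theta)\xi_{j,k+1}.$$
The following is a variant of the construction in [GS].

**Lemma 2.3.** *If $\sigma$ has $\theta$-defect at most $\delta$, there is a column $W\in M_{M^2\times1}(A)$ with $W^*W=1$ and $\|W\sigma-\rho_MW\|=O(M^{-1}+M\delta)$.*

*Proof.* The unit vector $a_j=\sqrt{2/M}\sin(\pi j/M)$, $0\le j<M$, is within $O(1/M)$ of its cyclic shift. Put $W_{j,k}=a_ja_k(u^jv^k)^*$.

The first unitary of $\rho_M$ turns the $(j,k)$ entry, for $j\ge1$, into $a_{j-1}a_k(u^jv^k)^*u$. The second turns it, for $k\ge1$, into $a_ja_{k-1}\big((u^jv^k)^*v+O(M\delta)\big)$. The entries with $j=0$, respectively $k=0$, contribute $a_{M-1}=O(1/M)$. ∎

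## 3. Proof of Theorem C

Increasing $\delta$ if necessary, assume $\delta\ge q^{-2}$, and put $\eta=q\delta\ge1/q$. We must prove $d(\sigma,\sigma')=O(\eta)$, so we may assume that $\eta$ is small. Put
$$w=\frac1{2q},\qquad m=\lfloor c/\eta\rfloor,$$
where $c\le1/10$ is an absolute constant fixed in Lemma 3.2. Then $2\le m\le q/10$ and $1/m=O(\eta)$.

The plan is to cut the spectrum of $u$ near each point $kw$. A cut can be transported by $v$ for about $m$ steps, after which it must be restarted. The resulting structure will determine the pair up to $O(\eta)$.

For $k\in\mathbb Z/2q$ write $k'=k+2p$, and call $k\mapsto k'$ a *step*. The even residues form one cycle of length $q$ under this map, and so do the odd residues.

**Lemma 3.1.** *There is $Y\subset\mathbb Z/2q$ such that:*

- **(Y1)** *every $k$ reaches $Y$ in at most $20m$ steps;*
- **(Y2)** *the residues $y-i+2pj$, for $y\in Y$, $i\in\{0,1\}$ and $0\le j<m$, are pairwise distinct.*

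*Proof.* Choose points on the even cycle with successive gaps between $10m$ and $20m$ steps. Call an odd $k$ *free* if both $k-1$ and $k+1$ are at least $m$ steps, in either direction, from every chosen point. Among any $10m$ successive points of the odd cycle, at most $8m$ are not free.

Add a maximal set of free points that are mutually at least $m$ steps apart. Then (Y2) holds. Every odd $k$ reaches a free point after between $m$ and $11m$ steps. By maximality it reaches $Y$ within $12m$ steps. ∎

Fix such a $Y$, and put $\hat Y=Y\cup(Y-1)$. By (Y2), $Y$ contains no two adjacent residues. The set $\mathbb Z/2q$ splits into *segments* $k_0,k_0',k_0'',\dots$, each starting one step after a point of $Y$ and ending at the next point of $Y$.

A *partition* is a family of projections $(E_k)_{k\in\mathbb Z/2q}$ with sum $1$. Put
$$u_E=\sum_ke(kw)E_k,\qquad B_k=E_{k-1}+E_k.$$
A unitary $v$ is *adapted* to the partition if
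$$vE_kv^*=E_{k'}\quad(k\notin\hat Y),\qquad vB_yv^*=B_{y'}\quad(y\in Y).$$

**Lemma 3.2.** *Let $(u,v)$ have defect at most $2\delta$. Suppose $u$ has finite spectrum, with spectral projections $\chi(\cdot)$. Then there are a partition with $E_k\ge\chi(kw+[w/4,3w/4))$ and an adapted unitary $\hat v$ such that $\|(u,v)-(u_E,\hat v)\|=O(\eta)$.*

*Proof.* Let $D_k=\chi(kw+[-w/2,w/2))$. We first split $D_k=d_k+c_k$ into projections such that
$$d_k\ge\chi(kw+[-w/2,-w/4)),\qquad c_k\ge\chi(kw+[w/4,w/2)),\tag{2}$$
$$\|d_{k'}vc_k\|+\|c_{k'}vd_k\|=O(\eta)\qquad(k\notin Y).\tag{3}$$

Take $[0,1]$-valued functions $\varphi,\psi,\xi$ as in (E1), with $r=w$, such that:

- $\varphi=0$ on $[-w/2,-w/16]$ and $\varphi=1$ on $[w/16,w/2]$;
- $\psi=1$ on $[-w/16,w/16]$, and $\psi$ is supported in $[-w/8,w/8]$;
- $\xi=1$ on $[-w/8,w/8]$, and $\xi$ is supported in $[-w/4,w/4]$.

Along a segment $k_j=k_0+2pj$, put $u_j=e(-k_jw)v^{-j}uv^j$. Then $\|u_{j+1}-u_j\|\le2\delta$. Define
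$$a=\big((1_{[0,w/2)}-\varphi)1_{[-w/2,w/2)}\big)(u_0),\qquad t_j=\varphi(u_j)+\psi(u_j)\,a\,\psi(u_j).$$
By (E1), $t_j$ and $\xi(u_j)$ change by $O(\eta)$ at each step. Also $(t_0^2-t_0)\xi(u_0)=0$. By (Y1) we can therefore fix $c$ so that, along every segment,
$$\|(t_j^2-t_j)\xi(u_j)\|=O(m\eta)\le\tfrac1{10}.$$

The element $t_j$ commutes with $1_{[-w/8,w/8]}(u_j)$ and with $D^{(j)}=1_{[-w/2,w/2)}(u_j)=v^{-j}D_{k_j}v^j$. It equals $0$ on the spectral subspace of $u_j$ for $[-w/2,-w/8)$, and it equals $1$ on the one for $(w/8,w/2)$. Hence the spectrum of $t_jD^{(j)}$ misses $(\frac14,\frac34)$.

Let $D^{(j)}=d^{(j)}+c^{(j)}$ be the splitting into the lower and upper spectral parts. The standard estimate for spectral subspaces separated by a gap of length $\frac12$ gives
$$\|d^{(j+1)}c^{(j)}\|,\ \|c^{(j+1)}d^{(j)}\|\le2\|t_{j+1}-t_j\|.$$
So $c_{k_j}=v^jc^{(j)}v^{-j}$ and $d_{k_j}=v^jd^{(j)}v^{-j}$ satisfy (2) and (3).

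Put $E_k=c_k+d_{k+1}$. Both $u$ and $u_E$ are within $O(w)$ of $\sum e(kw)D_k$.

Apply (E2) to $v$ with $r=w/4$. This gives $v_0$ with $\|v-v_0\|=O(\eta)$. By (2), the range of $v_0c_k$ lies under $d_{k'}+E_{k'}$, and the range of $v_0d_k$ lies under $E_{k'-1}+c_{k'}$. Therefore
$$v_0=\sum_kE_{k'}v_0E_k+\sum_k\big(d_{k'}v_0c_k+c_{k'}v_0d_k\big).$$
The terms of the second sum have orthogonal domains and orthogonal ranges. By (3), deleting those with $k\notin Y$ changes $v_0$ by $O(\eta)$.

The resulting element is invertible. It intertwines $E_k$ with $E_{k'}$ for $k\notin\hat Y$, and $B_y$ with $B_{y'}$ for $y\in Y$. Let $\hat v$ be its polar part. ∎

**Lemma 3.3.** *Let $v,\tilde v$ be adapted to the same partition in $A\in\mathcal C$, with $[v]=[\tilde v]$. Suppose that $K_1(A)=0$ or that all $E_k\ne0$. Then $d\big((u_E,v),(u_E,\tilde v)\big)=O(\eta)$.*

*Proof.* Split $\mathbb Z/2q$ into *strands*, each starting one step after a point of $\hat Y$ and ending at the next point of $\hat Y$. At the first point $k$ of each strand choose $z_k\in U(E_kAE_k)$. Continue along the strand by $z_{k'}=\tilde vz_kv^*$. Put $z=\sum z_k$, which commutes with $u_E$.

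The unitary $t=\tilde v^*zvz^*$ is the identity on $E_k$ for $k\notin\hat Y$. On each $B_y$ it restricts to a unitary $t_y$, and $\sum_y[t_y]=0$ in $K_1(A)$.

Regard the strands as the edges of a graph with vertex set $Y$. This graph is connected, because the even cycle meets every set $\{y-1,y\}$. Changing the class of the initial unitary of a strand by $\alpha\in K_1(A)$ adds $\alpha$ to $[t_y]$ at its initial vertex, and subtracts $\alpha$ at its terminal vertex. By (F1) and (F3) we can therefore arrange that every $[t_y]$ is zero.

Conjugate by $z$ and apply (F2). After a perturbation of size at most $\eta$, we may assume
$$v=\tilde v\exp(iH),\qquad H=H^*=\sum_{y\in Y}B_yHB_y,\qquad\|H\|\le\pi.$$
Put $H_j=\tilde v^jH\tilde v^{-j}$ for $0\le j<m$. By (Y2), $H_j$ is a sum of elements of the corners given by the $B_{y+2pj}$, and all these corners are mutually orthogonal. Hence
$$Z=\exp\Big(-i\sum_{j=1}^{m-1}\Big(1-\frac jm\Big)H_j\Big)$$
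commutes with $u_E$ up to $O(w)$. Moreover,
$$\tilde v^*ZvZ^*=(\tilde v^*Z\tilde v)\exp(iH_0)Z^*=\exp\Big(\frac im\sum_{j=0}^{m-1}H_j\Big),$$
which is within $\pi/m$ of $1$. ∎

Given a partition with an adapted unitary, define $F:\mathbb Z\to K_0(A)$ by $F(0)=0$ and $F(k+1)-F(k)=[E_k]$. Adaptedness shows that $F(k+2p)-F(k)$ takes the same value at successive integers outside $Y$. Thus, with $n=[1]$ and some $b\in K_0(A)$,
$$F(k+2q)=F(k)+n\quad(k\in\mathbb Z),\qquad F(k+2p)=F(k)+b\quad(k\notin Y).\tag{4}$$
The integer solutions of these equations are nearly linear.

**Lemma 3.4.** *Let $F:\mathbb Z\to\mathbb Z$ be nondecreasing, with $F(0)=0$, and let it satisfy (4) with integers $n\ge1$ and $b$. Let $E_k\in M_n$ project onto the coordinates $F(k)\le t<F(k+1)$ modulo $n$. Then $S_n^b$ is adapted, $\|u_E-\Omega_n\|=O(\eta)$, and $|b/n-\theta|=O(\eta)$.*

*Proof.* Adaptedness follows directly from (4).

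Consider the walk that sends $k$ to $k+2p$ if $k\notin Y$, and to $k+1+2p$ if $k\in Y$. Each move increases $F$ by at least $b$. By (Y2), moves of the second kind are at least $m$ moves apart. The same argument with $k-1$ in place of $k+1$ gives the opposite inequality. So, with $l=\lceil q/m\rceil$,
$$F(k+2pj-l)\le F(k)+jb\le F(k+2pj+l)\qquad(0\le j\le q).$$
In terms of the $2q$-periodic function $\Delta(k)=F(k)/n-kw$, this reads
$$\Delta(k+2pj-l)-lw\le\Delta(k)+j(b/n-\theta)\le\Delta(k+2pj+l)+lw.$$
Taking $j=q$ and averaging over $k$ gives $q|b/n-\theta|\le lw$. Hence $\Delta(k)\le\Delta(k+2pj+l)+2lw$ for $0\le j<q$.

The numbers $2pj$ cover all even residues, and $\Delta(k)\le\Delta(k+1)+w$ by monotonicity. So the oscillation of $\Delta$ is at most $(2l+1)w=O(\eta)$. Since $\Delta(0)=0$, we get $|t/n-kw|=O(\eta)$ whenever $F(k)\le t<F(k+1)$. ∎

**Proposition 3.5.** *Theorem C holds for matrix algebras. It also holds if all four $K_1$-classes vanish and the spectra of $u$ and $u'$ contain all the points $e((k+\frac12)w)$.*

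*Proof.* By (F2), perturb $u$ slightly so that it has finite spectrum, and apply Lemma 3.2. In the second case of the proposition, every $E_k$ is nonzero. Let $F$ and $b$ be as in (4).

In any abelian group, the solutions of (4) are freely parametrized by $n$, $b$, and the value of $F$ at one integer lift of the first point of each segment. The increments $F(k+1)-F(k)$ are given by finitely many integer linear forms in these parameters. Lemma 2.1 therefore gives $g_i>0$ and nondecreasing integer solutions $(F_i,n_i,b_i)$ with
$$[E_k]=\sum_i\big(F_i(k+1)-F_i(k)\big)g_i,\qquad[1]=\sum_in_ig_i,\qquad b=\sum_ib_ig_i.$$
For a matrix algebra, simply take $F$ itself. Discard the terms with $n_i=0$, which have $b_i=0$, and normalize $F_i(0)=0$.

Let $\nu$ be the standard pair with data $(n_i,b_i,g_i)$. The sum of the partitions from Lemma 3.4 has the same $K_0$-classes as $(E_k)$. By cancellation, we may assume that the two partitions are equal. Lemmas 3.3 and 3.4 now give $d(\sigma,\nu)=O(\eta)$. In particular,
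$$b_\theta(\sigma)=b_\theta(\nu)=b.$$

The same argument applies to $\sigma'$, so its function $F'$ satisfies (4) with the same $n$ and $b$. Apply Lemma 2.1 to the parameters of $F$ and $F'$ together, using common variables for $n$ and $b$. This produces a single standard pair $\nu$ with $d(\sigma,\nu)=O(\eta)$ and $d(\sigma',\nu)=O(\eta)$. ∎

**Proof of Theorem C.** Let $A$ be infinite-dimensional, and put $b=b_\theta(\sigma)$. We construct a model $\mu$ depending only on $[u]$, $[v]$ and $b$, and show that $d(\sigma,\mu)=O(\eta)$. The same then holds for $\sigma'$.

*The model.* Choose matrix units $(e_{ij})_{i,j\le q^2}$ in $A$ with $g=e_{11}\ne0$ and $q^2\tau(g)<\frac12$ for all $\tau$. They carry a copy of $\rho_q$, which has Bott class $pq[g]$. For $f_0=1-\sum e_{ii}$, formula (1) gives
$$|\tau(b-pq[g])-\theta\tau(f_0)|=|\tau(b)-\theta|<\delta\,\tau(f_0).$$
Lemma 2.2 in $f_0Af_0$ therefore gives a pair $\mu=\mu_0\oplus\rho_q$ with the invariants of $\sigma$ and with defect at most $2\pi\delta$.

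*Adding a small summand.* Let $f\in A$ be a sum of $6q$ orthogonal equivalent nonzero projections, with $(1+2q^4)\tau(f)<\tau(g)$ for all $\tau$. In $fAf$ take three copies of $(\Omega_{2q},S_{2q}^{2p})$. Modify two of them by Lemma 2.2(2), and multiply the first unitary of the third by $e(w/2)$. In this way we obtain an exact pair $\kappa$ with $K_1$-classes $-[u]$ and $-[v]$, whose first unitary has every $e((k+\frac12)w)$ in its spectrum.

Proposition 3.5 gives a unitary $Z\in(1\oplus f)M_2(A)(1\oplus f)$ with
$$\|Z(\sigma\oplus\kappa)Z^*-\mu\oplus\kappa\|=O(\eta).$$
The partial isometries $J_2=0\oplus f$ and $J_1=ZJ_2$ both intertwine $\kappa$ with $\mu\oplus\kappa$ up to $O(\eta)$.

*Cancelling the summand.* We find a third such partial isometry, almost orthogonal to both. The positive element $a=\sum_ie_{1i}J_1J_1^*e_{i1}\in gAg$ has $\tau(a)\le\tau(f)$. Approximating $a$ by an element with finite spectrum, we find a projection $g'\le g$ with
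$$\|g'ag'\|\le2q^{-4},\qquad(g-g')a(g-g')\ge\tfrac12q^{-4}(g-g').$$
Then $\tau(g-g')\le2q^4\tau(f)$, so $\tau(f)<\tau(g')$ and $f\precsim g'$. The projection $\hat g=\sum_ie_{i1}g'e_{1i}$ satisfies $\|\hat gJ_1\|^2\le q^2\|g'ag'\|\le2q^{-2}$.

Apply Lemma 2.3 to $\kappa$ with $M=q$, and embed $f$ in $g'$. This gives a partial isometry $J_3$, with initial projection $0\oplus f$ and range under $\hat g$, that intertwines $\kappa$ with $\mu\oplus\kappa$ up to $O(1/q)$. We have $J_2^*J_3=0$ and $\|J_1^*J_3\|=O(\eta)$.

For $i=1,2$, put $R_i=1-(J_i-J_3)(J_i-J_3)^*$. Up to $O(\eta)$, the element $R_i$ is unitary, commutes with $\mu\oplus\kappa$, and exchanges $J_i$ with $J_3$. So, up to $O(\eta)$, the element $R_2R_1Z$ is unitary, fixes $0\oplus f$, and intertwines $\sigma\oplus\kappa$ with $\mu\oplus\kappa$. The polar part of its upper left corner conjugates $\sigma$ to within $O(\eta)$ of $\mu$. ∎

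## 4. Rational angles and small defect

Fix a smooth rank-one Bott projection $\Pi_0:\mathbb T^2\to M_2$. If unitaries $U,V$ have small commutator, then $\sum\hat\Pi_0(j,k)\otimes U^jV^k$ is close to a projection. Its class minus $[e_{11}]$ is the usual element $\operatorname{bott}(U,V)$. We choose the orientation so that the Exel trace formula [HL, §3] reads
$$\tau(\operatorname{bott}(U,V))=\frac1{2\pi i}\tau\big(\log(UVU^*V^*)\big).$$

Let $\theta=p/q$ be in lowest terms, and let $\sigma=(u,v)$ have small defect. The pair
$$\Sigma=(U,V)=(u\otimes\Omega_q^*,\ v\otimes S_q^p)\quad\text{in }A\otimes M_q$$
has $\|[U,V]\|$ equal to that defect. Put $x(\sigma)=\operatorname{bott}(U,V)\in K_0(A)$. This class is additive, natural, and unchanged by small perturbations. It satisfies
$$\tau(x(\sigma))=q\,(\tau(h)-\theta).\tag{5}$$

Theorem B is the case $q=1$ of the next result.

**Proposition 4.1.** *There is an absolute $c_0>0$ with the following property. Let $A$ be unital of stable rank one. If $\sigma$ has defect at most $\delta\le c_0q^{-2}$ and $x(\sigma)=0$, then $\sigma$ is within $O(\sqrt\delta)$ of an exact pair.*

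We will apply qualitative results separately on the squares and edges of a grid whose mesh is a large multiple of $\sqrt\delta$.

### A local lemma

On the closed unit disc $\overline{\mathbb D}$, put
$$r(z)=\frac{z}{\max(|z|,\frac12)},\qquad\lambda(z)=(2|z|-1)_+.$$
Fix a Lipschitz rank-one projection $\Pi:\overline{\mathbb D}\to M_2$, equal to $e_{11}$ for $|z|\ge\frac12$, such that $[\Pi]-[e_{11}]$ generates $K_0(C_0(\frac12\mathbb D))$. Orient it in the same way as $\Pi_0$.

Let $z$ be a normal contraction and $a$ a positive contraction with
$$\|[z,a]\|\le\varepsilon',\qquad\|(a-a^2)(1-|z|)\|\le\varepsilon'.\tag{6}$$
For small $\varepsilon'$, the element $e_{11}+a(\Pi(z)-e_{11})a$ is close to a projection. Let $\operatorname{ind}(z,a)$ be its class minus $[e_{11}]$.

**Lemma 4.2.** *For each $\varepsilon>0$ there is $\varepsilon'>0$ with the following property. Suppose (6) holds in a unital algebra $D$ of stable rank one, and $\operatorname{ind}(z,a)=0$. Then there is a unitary $y\in D$ with $\|[y,a]\|\le\varepsilon$ and $\|(y-r(z))\lambda(z)\|\le\varepsilon$.*

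*Proof.* Suppose not. A sequence of counterexamples gives commuting elements $z,a$ of $\mathcal Q=\prod D_n/\bigoplus D_n$ with $(a-a^2)(1-|z|)=0$.

Let $t=(1-2|z|)_+$. Let $J_0$ and $J_1$ be the hereditary subalgebras of $\mathcal Q$ generated by $(1-a)t$ and $at$. They are orthogonal, and $a$ acts on them as $0$ and $1$ respectively. Their sum $J$ is an ideal of $E=C^*(1,z)+J$, and $r(z)$ is unitary modulo $J$.

By naturality, the index of $r(z)$ in $K_0(J_0)\oplus K_0(J_1)$ is, up to sign, the image of $[\Pi]-[e_{11}]$ under $\phi\mapsto((1-a)\phi(z),\,a\phi(z))$. The second component vanishes in $K_0(\mathcal Q)$, by the hypothesis and cancellation in each $D_n$. The sum of the two components also vanishes there, since it factors through $K_0(C(\overline{\mathbb D}))$. By the injectivity in (F1), the index is zero.

It follows that $r(z)+J$ contains a unitary $y$. This is trivial if $1\in J$. Otherwise, lift the class of $r(z)\oplus r(z)^*$ to a unitary $T\in M_2(E)$. By cancellation in $\tilde J$, there is a unitary $T'\in1+M_2(J)$ conjugating $Te_{11}T^*$ to $e_{11}$. Take $y=(T'T)_{11}$.

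This $y$ commutes with $a$, and $(y-r(z))\lambda(z)=0$ because $J\lambda(z)=0$. Lifting $y$ to a sequence of unitaries gives a contradiction. ∎

### Proof of Proposition 4.1

Let $\ell$ be a large integer, to be fixed as an absolute constant, and put $c_0=\ell^{-4}$. Choose a multiple $N$ of $q$ such that $M=\ell N$ lies in $[\delta^{-1/2},2\delta^{-1/2}]$. Then $N\ge\ell$.

In this proof, $o(1)$ denotes a quantity that tends to $0$ as $\ell\to\infty$, uniformly in all other data. We write $X\approx X'$ for $\|X-X'\|=o(1)$. A function on $\mathbb T^2$ is *tame* if it has supremum norm $O(1)$ and Lipschitz constant $O(N)$. Let $\mathbf z$ be the pair of coordinate unitaries in $C(\mathbb T^2)$.

Divide $\mathbb T^2$ into $N^2$ half-open squares $Q$ of side $1/N$, and let $\Gamma$ be the union of their boundaries. The group $G=(\frac1q\mathbb Z/\mathbb Z)^2$ acts on $\mathbb T^2$ by translation, and it acts freely on the squares and on the edges. It also acts on $M_q$: the element $(\gamma_1,\gamma_2)$ multiplies $\Omega_q^*$ by $e(\gamma_1)$ and $S_q^p$ by $e(\gamma_2)$. The fixed algebra in $A\otimes M_q$ is $A\otimes1$.

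Every choice below is made for one square or edge in each orbit, and is then transported by $G$. Thus all homomorphisms will be equivariant and all isometries invariant.

**Step 1: dilation.** Tensor Lemma 2.3 with $(\Omega_q^*,S_q^p)$. We obtain a homomorphism $\pi:C(\mathbb T^2)\to\mathcal B=M_{M^2}(A\otimes M_q)$, with spectrum in $(\frac1M\mathbb Z/\mathbb Z)^2$, and an isometry $W$ with
$$\|W\Sigma-\pi(\mathbf z)W\|=O(1/M).$$
Let $P=WW^*$. We claim that
$$[P,\pi(\phi)]\approx0\quad\text{uniformly for tame }\phi.\tag{7}$$
Apply (E2) to $P$ in both coordinates, with angle $0$ and radius $L/M$. Up to an error $O(1/L)$, this writes $P$ as a sum of $O(L^2)$ contractions, each of which translates the spectrum by a fixed vector of length $O(L/M)$. Hence the commutator in (7) is $O(1/L+L^3/\ell)$. Take $L=\ell^{1/4}$.

**Step 2: the local index.** Identify each $\overline Q$ with $\overline{\mathbb D}$ by a map $\zeta_Q$, obtained by translating and rescaling one fixed orientation-preserving bi-Lipschitz map. Let $1_Q$ denote the spectral projection of $\pi$ for $Q$, and put
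$$z_Q=\pi(\zeta_Q1_Q),\qquad a_Q=1_QP1_Q.$$
The function $\zeta_Q$ has a tame extension. So does $1-|\zeta_Q|$, extended by zero. Also $a_Q-a_Q^2=1_QP(1-1_Q)P1_Q$. Thus (7) gives (6) in $1_Q\mathcal B1_Q$, with $\varepsilon'=o(1)$.

Extend $\Pi\circ\zeta_Q$ by $e_{11}$ to a projection $\Pi_Q$ on $\mathbb T^2$. By (7),
$$e_{11}+a_Q(\Pi(z_Q)-e_{11})a_Q\approx e_{11}(1-P)+P\pi(\Pi_Q)P.$$
So the image of $\operatorname{ind}(z_Q,a_Q)$ in $K_0(A)$ is $[W^*\pi(\Pi_Q)W]-[e_{11}]$, where an approximate projection stands for a nearby projection.

There is a path of tame projections from $\Pi_Q$ to $\Pi_0$: translate and enlarge $Q$ to a fixed square, and then use a fixed homotopy. By (7), the map $W^*\pi(\cdot)W$ turns this into a path of approximate projections. Its endpoint is within $O(1/M)$ of $\sum\hat\Pi_0(j,k)\otimes U^jV^k$. Therefore
$$\operatorname{ind}(z_Q,a_Q)\ \text{maps to}\ x(\sigma)\ \text{in }K_0(A).\tag{8}$$

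We need one more estimate. Put $P^\circ=P-\sum_Qa_Q$, and let $\bar\lambda$ be the function equal to $\lambda\circ\zeta_Q$ on each $Q$. The element $\sum a_Q$ is the average of $\epsilon P\epsilon$ over all choices of signs $\epsilon=\sum\pm1_Q$. Each function $\epsilon(1-\bar\lambda)$ is tame, because $1-\bar\lambda$ vanishes on $\Gamma$. So (7) gives $\epsilon P\epsilon\,\pi(1-\bar\lambda)\approx P\pi(1-\bar\lambda)$. Hence
$$P^\circ\pi(1-\bar\lambda)\approx0,\qquad[P^\circ,\pi(\phi)]\approx0\quad(\phi\text{ tame}).\tag{9}$$
Steps 1 and 2 have not used the hypothesis $x(\sigma)=0$.

**Step 3: moving the spectrum onto $\Gamma$.** By (8) and (F1), every local index vanishes. Lemma 4.2 gives unitaries $y_Q\in1_Q\mathcal B1_Q$, with errors $o(1)$. Define
$$\pi_1(\phi)=\sum_Q(\phi\circ\zeta_Q^{-1})(y_Q).$$
This homomorphism has spectrum in $\Gamma$. On each $1_Q$, both $\pi_1(\mathbf z)$ and $\pi(\mathbf z)$ are within $O(1/N)$ of the same pair of scalars. So $\|\pi_1(\mathbf z)-\pi(\mathbf z)\|=O(1/N)$.

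We check that (7) holds for $\pi_1$. Let $\phi$ be tame. The functions $\phi\circ\zeta_Q^{-1}$ on the circle are uniformly Lipschitz, so they are uniformly approximable by trigonometric polynomials of bounded degree. Lemma 4.2 therefore gives
$$\Big[\sum_Qa_Q,\pi_1(\phi)\Big]\approx0,\qquad\pi_1(\phi)\pi(\bar\lambda)\approx\pi(\tilde\phi)\approx\pi(\bar\lambda)\pi_1(\phi).$$
Here $\tilde\phi=\bar\lambda\cdot(\phi\circ\zeta_Q^{-1}\circ r\circ\zeta_Q)$ on $Q$. This function agrees with $\phi$ on $\Gamma$ and is tame. By (9),
$$P^\circ\pi_1(\phi)\approx P^\circ\pi(\tilde\phi)\approx\pi(\tilde\phi)P^\circ\approx\pi_1(\phi)P^\circ.$$
Thus $[P,\pi_1(\phi)]\approx0$.

Next we make the spectrum finite again. Let $\Lambda=\Gamma\cap(\frac1M\mathbb Z/\mathbb Z)^2$. Let $(\psi_s^2)_{s\in\Lambda}$ be the piecewise linear partition of unity on $\Gamma$ with these nodes. Put
$$W_1=(\pi_1(\psi_s))_{s\in\Lambda},\qquad\pi_2(\phi)=\operatorname{diag}(\phi(s))\in M_\Lambda(\mathcal B),$$
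where $G$ also permutes $\Lambda$. The column $W_1$ is an isometry, and $\|W_1\pi_1(\phi)-\pi_2(\phi)W_1\|\le\operatorname{Lip}(\phi)/M$. With $W_2=W_1W$ and $P_2=W_2W_2^*$, we have
$$\|W_2\Sigma-\pi_2(\mathbf z)W_2\|=O(1/N),\qquad[P_2,\pi_2(\phi)]\approx0\quad(\phi\text{ tame}).$$

**Step 4: the edges.** Identify each open edge $I$ of $\Gamma$ with $(0,1)$. Let $1_I$ be its spectral projection for $\pi_2$, and let $h_I$ be the coordinate of $I$, viewed in that corner. Then $[h_I,1_IP_21_I]\approx0$. By (F4), the corner contains commuting self-adjoint elements
$$h_I'\approx h_I,\qquad a_I\approx1_IP_21_I,\qquad0\le h_I'\le1.$$
Define $\pi_3$ by replacing each $h_I$ with $h_I'$, and leaving $\pi_2$ unchanged at the vertices of $\Gamma$. For tame $\phi$ we have $\pi_3(\phi)\approx\pi_2(\phi)$, and so $[P_2,\pi_3(\phi)]\approx0$.

Choose nonnegative tame functions with $\sum_o\phi_o^2+\sum_I\phi_I^2=1$ on $\Gamma$. Here $o$ ranges over the vertices, $\phi_o$ is supported within distance $1/(3N)$ of $o$, and $\phi_I|_\Gamma$ is supported inside $I$. Put
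$$a=\sum_o\pi_3(\phi_o)P_2\pi_3(\phi_o)+\sum_I\phi_I(h_I')\,a_I\,\phi_I(h_I').$$
Every signed sum $\phi_\epsilon$ of these functions is tame on $\Gamma$. Averaging $\pi_3(\phi_\epsilon)P_2\pi_3(\phi_\epsilon)\approx P_2\pi_3(\phi_\epsilon^2)$ over the signs shows that $a\approx P_2$. In this comparison, the errors from replacing $1_IP_21_I$ by $a_I$ lie in orthogonal corners.

Let $\vartheta:\Gamma\to\Gamma$ collapse the two outer thirds of each edge to its endpoints and stretch the middle third over the whole edge. Put $\pi_4(\phi)=\pi_3(\phi\circ\vartheta)$. Then $\pi_4$ commutes exactly with $a$. It commutes with the vertex terms because $\phi\circ\vartheta$ is constant on the support of $\phi_o$. It commutes with the edge terms because $[h_I',a_I]=0$. Also $\|\pi_4(\mathbf z)-\pi_2(\mathbf z)\|=O(1/N)$.

**Step 5: compression.** For large $\ell$, the projection $P'=1_{(1/2,\infty)}(a)$ commutes with $\pi_4$ and satisfies $\|P'-P_2\|\le\frac12$. The polar part $W'$ of $P'W_2$ is an isometry with range projection $P'$. Since $P'$ commutes with $\pi_4$, (E3) gives
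$$\|W'\Sigma-\pi_4(\mathbf z)W'\|=O(1/N).$$
Hence $W'^*\pi_4(\mathbf z)W'$ is a commuting pair within $O(1/N)=O(\ell\sqrt\delta)$ of $\Sigma$.

By equivariance, this pair has the form $(\tilde u\otimes\Omega_q^*,\ \tilde v\otimes S_q^p)$. Commutativity then says that $(\tilde u,\tilde v)$ is exact. Fixing $\ell$ completes the proof. ∎

### Bott elements of trace zero

Condition (T) says only that $x(\sigma)$ vanishes on traces. We now treat that case.

**Proposition 4.3.** *There is an absolute $c_1>0$ with the following property. If $A\in\mathcal C$, and $\sigma$ satisfies (T) and has defect at most $\delta\le c_1q^{-2}$, then $\sigma$ is within $O(\sqrt\delta)$ of an exact pair.*

*Proof.* Let $x=x(\sigma)$. By (5), $\tau(x)=0$ for all $\tau$. By Proposition 4.1 we may assume $x\ne0$, so $A$ is infinite-dimensional. It suffices to move $\sigma$ by $O(\sqrt\delta)$ to a pair with defect at most $\delta/4$. The class $x$ is then unchanged, and iteration gives a geometrically convergent sequence.

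Use Steps 1 and 2 above, with $\ell$ a sufficiently large absolute constant. Let $1_Q'$ be the spectral projection of $\pi$ for $\{|\zeta_Q|\le\frac12\}$. We have
$$\|a_Q(\Pi(z_Q)-e_{11})a_Q\|\le\|1_Q'P1_Q'\|.$$
Since $x\ne0$, (8) forces $\|1_Q'P1_Q'\|\ge\frac14$. By real rank zero there are nonzero projections $g_Q\le1_Q'$ with $g_QPg_Q\ge g_Q/5$. Choose them equivariantly. By (9), $g=\sum g_Q$ satisfies $gPg\ge g/6$.

Choose integers $j,k$ with $qj-pk=1$, and let $y\in K_0(A)$ be positive, nonzero and of very small trace. By comparison there is a projection $f\in A$ with $[f]=kx+qy$. The element $b=jx+py$ satisfies $\tau(b)=\theta\tau(f)$ and $qb-p[f]=x$.

Lemma 2.2(1) gives a standard pair $\kappa$ in $fAf$ with $\sum b_ig_i=b$ and defect at most $\delta/4$. Applying (5) in each matrix summand gives
$$x(\kappa)=\sum_i(qb_i-pn_i)g_i=x.$$

Let $W_\kappa$ be the isometry of Step 1 for $\kappa$. Its range lies under $\hat f=1\otimes f\otimes1\in\mathcal B$, which commutes with $\pi$. If $y$ is small enough, then $1_Q\hat f\precsim g_Q$ for every $Q$. Summing equivariantly chosen partial isometries gives an invariant $t$ with $t^*t=\hat f$ and $gt=t$. Since $t$ commutes with every $1_Q$, it commutes with $\pi(\mathbf z)$ up to $O(1/N)$.

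The element $W^*tW_\kappa$ is invariant, so it equals $X\otimes1$ for some $X\in Af$. We have $X^*X\ge f/6$ and $\|X\kappa-\sigma X\|=O(\sqrt\delta)$. By (E3), the polar part $J$ of $X$ satisfies the same intertwining estimate.

Thus $f_1=1-JJ^*$ commutes with $\sigma$ up to $O(\sqrt\delta)$. Compression by $f_1$ changes a product of two generators by a product of two off-diagonal corners, which is $O(\delta)$. So $f_1\sigma f_1$ is within $O(\delta)$ of a pair $\sigma_1$ in $f_1Af_1$ with defect $O(\delta)$.

Since $\|\sigma-\sigma_1\oplus J\kappa J^*\|=O(\sqrt\delta)$, additivity gives $x(\sigma_1)=0$. For small $c_1$, Proposition 4.1 replaces $\sigma_1$ by an exact pair at cost $O(\sqrt\delta)$. The resulting direct sum has defect at most $\delta/4$. ∎

## 5. Proof of Theorem A

### Upper bound

Let $\sigma$ satisfy (T) and have defect at most $\delta$, and write $\omega=\omega_\theta(\delta)$.

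*Claim: within $O(\omega)$ of $\sigma$ there are pairs that satisfy (T) and have arbitrarily small defect.*

By (1), $\tau(b_\theta(\sigma))=\theta$ for all $\tau$. Lemma 2.2 gives a pair $\sigma'$ with the same $K_1$-classes and Bott class as $\sigma$, and with defect as small as we wish, in particular at most $\delta$. By (1), it satisfies (T). Since $d(\sigma,\sigma')\le2$, we may assume that $\omega$ is small.

Dirichlet's theorem gives coprime $p,q$ with
$$1\le q\le\frac{2\omega}\delta,\qquad|q\theta-p|<\frac\delta{2\omega}\le\frac\omega2.$$
There are three cases.

- If $q\theta\notin\mathbb Z$, then $\delta/\|q\theta\|_{\mathbb Z}>2\omega$. The definition of $\omega$ then forces $1/q\le\omega$.
- If $\theta=p/q$ and $\delta>c_1q^{-2}$, then $1/q=O(\sqrt\delta)=O(\omega)$.
- If $\theta=p/q$ and $\delta\le c_1q^{-2}$, then Proposition 4.3 proves the claim.

In the first two cases, $\sigma$ and $\sigma'$ have $p/q$-defect at most $\delta'=\delta+2\pi|\theta-p/q|$, and $q^{-1}+q\delta'=O(\omega)$. As $\omega$ is small, $b_{p/q}=b_\theta$ on both pairs. Theorem C gives $d(\sigma,\sigma')=O(\omega)$, which proves the claim.

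Now choose $\delta_n\to0$ with $\omega_\theta(\delta_n)\le2^{-n}\omega$, and apply the claim repeatedly. The resulting pairs converge to an exact pair within $O(\omega)$ of $\sigma$.

### Lower bound

Let $k\theta\notin\mathbb Z$. Take an exact pair $(u_0,v_0)$ with $\tau(u_0^k)=\tau(u_0^{2k})=0$. For irrational $\theta$, use the generators of the rotation algebra, which has tracial rank zero by [EE]. For rational $\theta$, use $(\Omega_n,S_n^{n\theta})$ with $n\theta\in\mathbb Z$ and $n>2k$. Put
$$a=u_0^k+u_0^{-k},\qquad s=\frac1{4\pi}\min\Big(\frac1k,\frac\delta{\|k\theta\|_{\mathbb Z}}\Big),\qquad u=u_0\exp(isa).$$
Then
$$uv_0u^*v_0^*=e(\theta)\exp\big(is(a-v_0av_0^*)\big),\qquad\|a-v_0av_0^*\|\le4\pi\|k\theta\|_{\mathbb Z}.$$
So $(u,v_0)$ satisfies (T) and has defect at most $\delta$.

Expanding the exponential gives $|\tau(u^k)-iks|\le2k^2s^2$, and hence $|\tau(u^k)|\ge ks/2$. On the other hand, every exact pair has $\tau(\tilde u^k)=0$, because $\tilde v^*\tilde u^k\tilde v=e(k\theta)\tilde u^k$. Therefore $\|u-\tilde u\|\ge s/2$. This gives the second term of $\omega_\theta(\delta)$.

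For the term $\sqrt\delta$, Dirichlet's theorem gives $k\le\delta^{-1/2}$ with $\|k\theta\|_{\mathbb Z}\le\sqrt\delta$. If $k\theta\notin\mathbb Z$, the bound just proved suffices.

Otherwise $\theta=p/q$ with $q\le\delta^{-1/2}$. Let $X,Y$ be anticommuting Pauli matrices. Put $s=\sqrt\delta/2$ and
$$u=\Omega_q\otimes\exp(isX),\qquad v=S_q^p\otimes\exp(isY).$$
The defect is $2\sin^2s\le\delta$. Condition (T) holds because the group commutator of the two exponentials lies in $SU(2)$.

Let $t=qs\le\frac12$. The unitaries $u^q$ and $v^q$ are within $t$ of $1$. If an exact pair lies at distance $\varepsilon$, its $q$-th powers commute, so
$$2\sin^2t=\|[u^q-1,v^q-1]\|\le4tq\varepsilon+2q^2\varepsilon^2.$$
This forces $q\varepsilon\ge t/4$, that is, $\varepsilon\ge\sqrt\delta/8$. For $q=1$, this also shows that Theorem B is optimal.

Both arguments remain valid after tensoring the matrix examples with a UHF algebra. This completes the proof of Theorem A. ∎

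### Proof of the Corollary

(1) If $\|k\theta\|_{\mathbb Z}\ge ck^{1-1/\alpha}$ for all $k$, then
$$\min\Big(\frac1k,\frac\delta{\|k\theta\|_{\mathbb Z}}\Big)\le k^{\alpha-1}\Big(\frac\delta{\|k\theta\|_{\mathbb Z}}\Big)^\alpha\le(\delta/c)^\alpha.$$
Conversely, suppose $\omega_\theta(\delta)\le K\delta^\alpha$. Taking $\delta=\|k\theta\|_{\mathbb Z}/k$ gives $1/k\le K\delta^\alpha$, which is the Diophantine inequality.

(2) If $kp/q\notin\mathbb Z$, then $\|kp/q\|_{\mathbb Z}\ge1/q$. So $\sqrt\delta\le\omega_{p/q}(\delta)\le\sqrt\delta+q\delta$.

(3) For $\theta=\delta\le\frac12$, the term $k=1$ gives $\omega_\theta(\delta)\ge1$. ∎
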